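\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\def\F{{\mathbb{F}}}
\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sr}{sign-rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Sign-rank lower bounds beyond the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sign-rank of a $\pm1$ matrix is the least rank of a real matrix with the same signs. Almost all $N\times N$ matrices have sign-rank $\Omega(N)$, but the best bound for an explicit matrix has been Forster's $\sqrt N$. We give an explicit $N\times N$ matrix of sign-rank $\Omega(N^{0.525}/\log^2N)$. For rectangular matrices we come close to the optimum: for every $\eps>0$ we give an explicit $n\times\mathrm{poly}(n)$ matrix of sign-rank $\Omega(n^{1-\eps})$, which can also be taken to have constant VC dimension. As a consequence we obtain explicit functions whose unbounded-error communication complexity is within a factor $1-\eps$ of the trivial upper bound.
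\end{abstract}

\section{Introduction}

A {\em sign matrix} is a matrix $S$ with entries $\pm1$. Its {\em sign-rank} is the least rank of a real matrix $M$ with $S_{ij}M_{ij}>0$ for all $i,j$. The fundamental lower bound on this quantity is Forster's theorem \cite{For02}: \emph{every $N\times N$ Hadamard matrix has sign-rank at least $\sqrt N$.} The notion goes back to Paturi and Simon \cite{PS86}, and Alon, Frankl and R\"odl \cite{AFR85} showed by counting that almost all $N\times N$ sign matrices have sign-rank $\Omega(N)$. To our knowledge, the exponent $1/2$ has not been improved for any explicit matrix, even one with $n$ rows and polynomially many columns. We call a family of matrices {\em explicit} if, given the finite field used to define it, each entry can be computed in time polynomial in the length of its indices.

Sign-rank characterizes unbounded-error communication, gives lower bounds for threshold circuits, and is the smallest dimension in which a concept class can be represented by halfspaces. Dvir, Saraf and Wigderson \cite{DSW14} used matrix scaling to prove {\em linear} rank bounds for square matrices given only their pattern of zeros, and they asked whether such techniques have anything to say about patterns of signs. In this paper we show that scaling leads past the square root for sign patterns as well. Our bounds are nearly optimal for rectangular matrices. For square matrices we gain a polynomial factor, but we do not reach a linear bound.

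\subsection{Sign-rank from higher moments}

We write $\|S\|$ for the spectral norm. The general form of Forster's theorem is the following.

\begin{thm}[\cite{For02}]\label{thm-forster}
Every $n\times N$ sign matrix $S$ has $\sr(S)\ge\sqrt{nN}/\|S\|$.
\end{thm}

Since $\|S\|\geq\sqrt N$, this bound never exceeds $\sqrt n$, however many columns there are. The spectral norm measures second moments of the columns. Our first result uses higher ones.

\begin{define}[Bounded moments]
A real $n\times N$ matrix with columns $Z_1,\ldots,Z_N$ is {\em $(k,H)$-bounded} if for every $a\in\R^n$,
$$\frac1N\sum_{j=1}^N\ip{a}{Z_j}^{2k}\le\big(H\|a\|_2^2\big)^k .$$
\end{define}

\begin{thm}\label{thm-moment}
Let $S$ be an $n\times N$ sign matrix, and let $Z$ be a $(k,H)$-bounded matrix with $S_{ij}Z_{ij}\ge1$ for all $i,j$. Then
$$\sr(S)\ge(n/H)^{k/(k+1)}.$$
\end{thm}

Taking $k=1$ and $Z=S$ recovers Theorem~\ref{thm-forster}. For larger $k$, we apply the theorem to the codewords of a dual BCH code.

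\begin{cor}\label{cor-bch}
Let $n=2^m$. Let $S$ be the $n\times n^k$ matrix with rows $x\in\F_{2^m}$, columns $c\in\F_{2^m}^k$, and entries
$$S_{x,c}=(-1)^{\Tr(c_1x+c_2x^3+\cdots+c_kx^{2k-1})}.$$
Then $\sr(S)\ge(n/k)^{k/(k+1)}$. For $k=m$ this is at least $n/(2\log_2n)$.
\end{cor}
\begin{proof}
Let $T$ be a non-empty set of rows of even size at most $2k$. The power sums $\sum_{x\in T}x^j$, for $1\le j\le2k$, are not all zero, by the Vandermonde determinant of $T\setminus\{0\}$. The sum for $2j$ is the square of the sum for $j$, so some odd $j$ gives a non-zero sum. Hence the product of the rows in $T$ has average zero. The $2k$-th moment of $\ip{a}{S_c}$ is therefore the same as for independent signs, which is at most $(2k-1)!!\,\|a\|_2^{2k}\le k^k\|a\|_2^{2k}$. So $S$ is $(k,k)$-bounded.
\end{proof}

\subsection{Square matrices}

Higher moments do not help when $N=n$, because taking $a$ to be a column forces $H\geq n^{1-1/k}$. We use a different property, the norms of {\em small submatrices}. The next theorem shows that Forster's bound can be nearly tight only if some submatrix of size about $\sqrt N\times\sqrt N$ has almost the largest possible norm.

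\begin{thm}\label{thm-local}
Let $S$ be an $N\times N$ sign matrix with $\|S\|\le\lambda$, and let $h=N/\sr(S)$. Then $S$ has a submatrix with at most $128\lambda^4/h^3$ rows and at most $20\lambda^2/h$ columns whose spectral norm is at least $h/3$.
\end{thm}

The Sylvester--Hadamard matrix does have such submatrices, and in fact it has constant ones. Avoiding them is the task of a two-source extractor for entropy rate below $1/2$, and we use the extractor of Bourgain \cite{Bou05}. For an odd prime $p$, let $\Tr$ and $\Nm$ be the trace and norm from $\F_{p^2}$ to $\F_p$. Let $\sigma(t)=1$ for $t\in\{0,1,\ldots,\frac{p-1}2\}$, and let $\sigma(t)=-1$ on the rest of $\F_p$.

\begin{thm}\label{thm-square}
Let $N=p^2-1$, and let $S$ be the $N\times N$ matrix
$$S_{x,y}=\sigma\big(\Tr(xy)+\Nm(xy)\big),\qquad x,y\in\F_{p^2}^*.$$
Then $\sr(S)=\Omega(N^{21/40}/\log^2N)$.
\end{thm}

For a matrix in which all submatrices have nearly optimal norm, Theorem~\ref{thm-local} gives $N^{3/5-o(1)}$. A linear bound for square matrices will thus need a further idea.

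\paragraph{Related work:} Forster's argument was extended to matrices with entries of unequal size in \cite{FKLMSS01,RS10}. Allowing $Z\ne S$ in Theorem~\ref{thm-moment} follows these works. The known lower bound methods and their limits are discussed in \cite{HHPTZ22}. The idea of finding clusters among correlated vectors after scaling appears in the work of Dvir, Saraf and Wigderson on locally correctable codes \cite{DSW17}. A similar square root barrier, for restricted isometries, was passed using additive combinatorics in \cite{BDFKK11}.

Our bound on submatrices follows the analysis of Bourgain's extractor in \cite{Bou05,Lew19} and the count of right angles in \cite{PS92}. It uses a Szemer\'edi--Trotter bound in characteristic $p$ (Lemma~\ref{lem-st}), {\em for which we claim no novelty}. The method of interpolating in point and direction variables comes from recent work in incidence geometry (see \cite{PSTX26}), and we expect that the planar statement is known there. We include a complete proof.

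\subsection{Communication and learning}

The unbounded-error communication complexity of a sign matrix $S$ is $\log_2\sr(S)+O(1)$ \cite{PS86}. If Alice holds $m$ bits, then $m+O(1)$ bits always suffice, and Theorem~\ref{thm-forster} cannot prove more than $m/2$. Corollary~\ref{cor-bch} and Theorem~\ref{thm-square} give the following.

\begin{cor}
There are explicit functions, with an $m$-bit input for Alice, whose unbounded-error communication complexity is at least
\begin{enumerate}
\item $0.525m-O(\log m)$, when Bob holds $m$ bits;
\item $(1-\eps)m-O_\eps(1)$, when Bob holds $O(m/\eps)$ bits;
\item $m-\log_2m-O(1)$, when Bob holds $m^2$ bits.
\end{enumerate}
\end{cor}

Now view each column as a concept on the set of rows. Alon, Moran and Yehudayoff \cite{AMY16} showed that there exist $n\times n$ matrices of VC dimension $d$ and sign-rank $n^{1-O(1/d)}$. Their explicit examples have sign-rank $\Omega(n^{1/2-1/(2d)})$. With polynomially many concepts, the stronger separation can be made explicit.

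\begin{thm}\label{thm-vc}
For every $\eps>0$ there are a constant $d$ and an explicit family of sign matrices with $n$ rows, at most $n^d$ columns, VC dimension at most $d$, and sign-rank $\Omega(n^{1-\eps})$.
\end{thm}

\subsection{Organization}
Section~\ref{sec:prelim} states the scaling theorem. Section~\ref{sec:rb} proves Theorems~\ref{thm-moment} and~\ref{thm-local}. The explicit square matrix is analyzed in Section~\ref{sec:square}, and Theorem~\ref{thm-vc} is proved in Section~\ref{sec:vc}.

\section{Preliminaries -- Scaling}\label{sec:prelim}

Multiplying rows and columns by positive numbers changes neither the rank of a matrix nor its signs. The following theorem selects a useful scaling.

\begin{thm}[Theorem 4.1 in \cite{For02}]\label{thm-scaling}
Let $n\ge r$, and suppose that every $r$ of the vectors $z_1,\ldots,z_n\in\R^r$ are linearly independent. Then there is an invertible matrix $T$ such that the unit vectors $x_i=Tz_i/\|Tz_i\|_2$ satisfy $\sum_ix_ix_i^t=\frac nrI$.
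\end{thm}

\begin{cor}\label{cor-scaling}
Let $S$ be an $n\times N$ sign matrix of sign-rank $r$. There are unit vectors $x_i,y_j\in\R^r$ with $S_{ij}\ip{x_i}{y_j}>0$ for all $i,j$, such that the matrix $X$ with rows $x_i$ satisfies, for every $y\in\R^r$,
\begin{equation}\label{eq-iso}
\|Xy\|_2^2=\tfrac nr\|y\|_2^2\qquad\text{and}\qquad\|Xy\|_\infty\le\|y\|_2 .
\end{equation}
\end{cor}
\begin{proof}
Take vectors $z_i,z_j'\in\R^r$ with $S_{ij}\ip{z_i}{z_j'}>0$. These inequalities are strict, so we may perturb the $z_i$ into general position. Apply $T$ to the $z_i$, apply $(T^{-1})^t$ to the $z_j'$, and normalize.
\end{proof}

\section{Proof of the rank bounds}\label{sec:rb}

Both proofs have the same two steps.

\paragraph{Step 1 -- Scaling:} We replace $S$ by the real matrix of Corollary~\ref{cor-scaling}. By (\ref{eq-iso}), each of its columns has at least $n/r$ significant entries. If there were many more, the spectral norm would already give a bound above $\sqrt n$. The difficulty is that the columns may be concentrated on few rows.

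\paragraph{Step 2 -- Handling concentrated columns:} For Theorem~\ref{thm-moment} we project a column of $Z$ onto the column space of $X$. Concentration then forces large coordinates, which higher moments detect. For Theorem~\ref{thm-local} we show that the large entries gather inside a small submatrix, and we apply the spectral argument again there.

\subsection{Proof of Theorem~\ref{thm-moment}}

Let $r=\sr(S)$ and $\rho=r/n$, and apply Corollary~\ref{cor-scaling}. The matrix $P=\rho XX^t$ is the orthogonal projection onto the column space of $X$. Its $i$th row $P_i$ has $\|P_i\|_2^2=P_{ii}=\rho$.

Fix a column $j$ and put $u=Xy_j$. By (\ref{eq-iso}),
$$\|u\|_\infty^2\le\rho\|u\|_2^2\le\rho\|u\|_\infty\|u\|_1 .$$
So the numbers $\pi_i=|u_i|/\|u\|_1$ form a probability distribution with $\pi_i\le\rho$ for all $i$. Since $Z_{ij}u_i\ge|u_i|$ and $Pu=u$,
\begin{equation}\label{eq-proj}
1\le\frac{\ip{Z_j}{u}}{\|u\|_1}=\frac{\ip{PZ_j}{u}}{\|u\|_1}\le\sum_i\pi_i\,|\ip{P_i}{Z_j}| .
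\end{equation}
Jensen's inequality gives $1\le\rho\sum_i\ip{P_i}{Z_j}^{2k}$. Averaging over $j$ gives $1\le\rho n(H\rho)^k$, which rearranges to $r\ge(n/H)^{k/(k+1)}$. \qed

\subsection{Proof of Theorem~\ref{thm-local}}

Apply Corollary~\ref{cor-scaling}, and let $M_{ij}=\ip{x_i}{y_j}$. The $j$th column $u_j=Xy_j$ of $M$ has $\|u_j\|_2^2=h$ and $\|u_j\|_\infty\le1$. Note that $h\ge1$. We first record the spectral argument in a form that applies to any submatrix.

\begin{lem}\label{lem-margin}
Let $A$ be a set of rows and $B$ a set of columns, and let $S_{A,B}$ be the corresponding submatrix. For all $a\in\R^A$ and $b\in\R^B$,
$$\sum_{i\in A,\,j\in B}|a_i|\,|b_j|\,|M_{ij}|\le\|S_{A,B}\|\,\|a\|_2\|b\|_2 .$$
\end{lem}
\begin{proof}
The left side equals $\sum_{i,j}S_{ij}\ip{|a_i|x_i}{|b_j|y_j}$. Use the definition of the spectral norm in each of the $r$ coordinates, and then apply Cauchy--Schwarz over the coordinates.
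\end{proof}

\paragraph{Choosing the columns.} Lemma~\ref{lem-margin}, with all weights equal to $1$, gives $\sum_j\|u_j\|_1\le\lambda N$. So the set $J$ of columns with $\|u_j\|_1\le2\lambda$ has size at least $N/2$. Let $\theta=h/(4\lambda)$, and call $(i,j)$ {\em heavy} if $j\in J$ and $|M_{ij}|\ge\theta$.

In a column $j\in J$, the entries that are not heavy contribute at most $\theta\|u_j\|_1\le h/2$ to $\|u_j\|_2^2$. The squares of all heavy entries therefore sum to at least $Nh/4$. In some row $i_0$ they sum to at least $h/4$. Among the columns that are heavy in row $i_0$, choose a minimal set $B$ with
$$\mu:=\sum_{j\in B}M_{i_0j}^2\ge h/4 .$$
By minimality, $\mu\le h/4+1\le5h/4$. Put $b_j=M_{i_0j}$ for $j\in B$. Then
$$|B|\le\frac{\mu}{\theta^2}\le\frac{20\lambda^2}{h},\qquad\|b\|_2^2=\mu,\qquad\|b\|_1\le\frac\mu\theta=\frac{4\lambda\mu}h .$$

\paragraph{Choosing the rows.} Let $y=\sum_{j\in B}b_jy_j$ and $v=Xy=\sum_{j\in B}b_ju_j$. We have $\|y\|_2\ge\ip{x_{i_0}}{y}=\mu$. Using (\ref{eq-iso}) and $B\subset J$,
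$$\|v\|_2^2\ge h\mu^2,\qquad\|v\|_1\le2\lambda\|b\|_1\le\frac{8\lambda^2\mu}h .$$
Let $A$ be the set of rows with $|v_i|\ge\|v\|_2^2/(2\|v\|_1)$, and let $a$ be the restriction of $v$ to $A$. The rows outside $A$ contribute at most half of $\|v\|_2^2$. Hence
$$\|a\|_2^2\ge\frac{h\mu^2}2,\qquad|A|\le\frac{2\|v\|_1^2}{\|v\|_2^2}\le\frac{128\lambda^4}{h^3}.$$

Finally, $a_i=\sum_{j\in B}b_jM_{ij}$ for $i\in A$, so Lemma~\ref{lem-margin} gives
$$\|a\|_2^2=\sum_{i\in A,\,j\in B}a_ib_jM_{ij}\le\|S_{A,B}\|\,\|a\|_2\sqrt\mu .$$
Thus $\|S_{A,B}\|\ge\sqrt{h\mu/2}\ge h/3$. \qed

\section{Proof of Theorem~\ref{thm-square}}\label{sec:square}

Let $S$ be the matrix of Theorem~\ref{thm-square}. We write $f\ll g$ for $f=O(g)$, with an absolute constant. For an additive character $\psi$ of $\F_p$, let $F_\psi$ be the matrix with entries $\psi(\Tr(xy)+\Nm(xy))$. Expanding $\sigma$ in characters gives
\begin{equation}\label{eq-fourier}
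S=\frac1p\,\mathbf 1+\sum_{\psi\ne1}c_\psi F_\psi,\qquad\sum_{\psi\ne1}|c_\psi|\ll\log p,
\end{equation}
where $\mathbf 1$ is the all-ones matrix. The second estimate is the usual bound on the Fourier coefficients of an interval. We need to bound the norm of $S$ and the norms of its small submatrices.

\subsection{The spectral norm}

We use two standard results on exponential sums. Let $\psi$ be a non-trivial additive character of $\F_p$, and let $\omega$ be any character of $\F_{p^2}^*$.

\begin{enumerate}
\item The function $a\mapsto-\sum_{\Nm z=a}\omega(z)\psi(\Tr z)$ on $\F_p^*$ is the trace function of a lisse $\ell$-adic sheaf $\mathcal K$ on $\mathbb G_m$. This Kloosterman sheaf has rank $2$, is pure of weight $1$, is tame at $0$, and has both slopes at $\infty$ equal to $1/2$ \cite[Theorem 4.1.1 and \S8.8]{Kat88}.
\item For a lisse sheaf on $\mathbb G_m/\F_p$ that is pure of weight $1$, the Frobenius eigenvalues on $H^1_c$ have absolute value at most $p$ \cite{Del80}.
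\end{enumerate}

\begin{lem}\label{lem-global}
$\|S\|\ll p\log p$.
\end{lem}
\begin{proof}
Let $\psi\ne1$. Up to a permutation of its columns, $F_\psi$ is a convolution on $\F_{p^2}^*$. Its singular values are the absolute values of the sums
$$\sum_{z\neq0}\omega(z)\psi(\Tr z+\Nm z)=\sum_{a\in\F_p^*}\psi(a)\sum_{\Nm z=a}\omega(z)\psi(\Tr z).$$
Up to sign, this is the sum of the traces of $\mathcal K\otimes\mathcal L_\psi$, where $\mathcal L_\psi$ is the Artin--Schreier sheaf. The tensor product is tame at $0$ and has both slopes at $\infty$ equal to $1$. So its groups $H^0_c$ and $H^2_c$ vanish, and $H^1_c$ has dimension $2$ by the Euler--Poincar\'e formula. The trace formula now gives $\|F_\psi\|\le2p$. Since $\|\frac1p\mathbf 1\|\le p$, the lemma follows from (\ref{eq-fourier}).
\end{proof}

\subsection{Incidence lemmas}

\begin{lem}\label{lem-st}
Consider $w$ points in the plane over a field of characteristic $p$. Let $k\ge4$ be an integer with $4w<kp$. Then at most $4w/k+64w^2/k^3$ lines contain $k$ or more of the points.
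\end{lem}
\begin{proof}
We prove the dual statement, with $w$ lines. Call a point {\em rich} if it lies on at least $k$ of them. After extending the field $\F$ and applying a projective transformation, all rich points are affine and the lines have equations $y=a_ix+b_i$.

Let $e=\lfloor k/2\rfloor$ and $d=\lfloor2w/(e+1)\rfloor$, so that $d\le4w/k<p$. Polynomials $Q(x,y,t)$ of total degree at most $d$ in $x,y$ and degree at most $e$ in $t$ form a space of dimension $(e+1)\binom{d+2}2>w(d+1)$. Hence there is a non-zero such $Q$ with
$$Q(x,a_ix+b_i,a_i)\equiv0\qquad\text{for all }i.$$
Dropping repeated factors preserves these identities, so we may assume that $Q$ is square-free.

Let $(x_0,y_0)$ be rich, and write $Q(x_0+s,y_0+ts,t)=\sum_jq_j(t)s^j$. The polynomial $q_j$ has degree at most $e+j$ and vanishes at $k$ distinct slopes. So $q_j=0$ for all $j<\ell$, where $\ell=k-e$.

Now work over the field $K=\F(t)$, and write
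$$Q(x,z+tx,t)=G(z)R(x,z),$$
where $R\in K[x,z]$ has no non-constant factor in $K[z]$. To each rich point attach $z_0=y_0-tx_0\in K$. Different points give different $z_0$, so at most $d$ rich points have $G(z_0)=0$. For each of the others, $R(x,z_0)$ is a non-zero polynomial divisible by $(x-x_0)^\ell$.

Suppose there is such a point. The polynomial $R$ is square-free by Gauss's lemma, and its degree is less than $p$. So the resultant in $x$ of $R$ and $\partial R/\partial x$ is a non-zero polynomial in $z$, of degree at most $d^2$. At $z=z_0$, both polynomials are divisible by $(x-x_0)^{\ell-1}$. Their Sylvester matrix then has corank at least $\ell-1$, so the resultant vanishes at $z_0$ to order at least $\ell-1\ge k/4$. Altogether there are at most $d+4d^2/k$ rich points.
\end{proof}

Let $\phi(x)=(x,\Nm x)\in\F_{p^2}\times\F_p$. For $A\subset\F_{p^2}$, let $E(A)$ be the number of solutions in $A$ of $\phi(x)+\phi(y)=\phi(z)+\phi(z')$.

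\begin{lem}\label{lem-energy}
If $|A|=w$, then $E(A)\ll w^2\log p+w^3/p$.
\end{lem}
\begin{proof}
View $\F_{p^2}$ as a plane over $\F_p$, with the symmetric bilinear form associated with $\Nm$. No non-zero vector is orthogonal to itself. The equation says that $z'=x+y-z$ and that $x-z$ is orthogonal to $y-z$.

At most $2w^2$ solutions have $x=z$ or $y=z$. In any other solution, the lines $L=zx$ and $L'=zy$ are distinct and perpendicular, and the pair $(z,L)$ determines $L'$. At the cost of a factor $2$, assume that $|L'\cap A|\le|L\cap A|$. Let $k_0=4+\lceil4w/p\rceil$.

If $|L\cap A|<k_0$, we choose $z$ and $x$ and then $y\in L'$. This gives at most $k_0w^2\ll w^2+w^3/p$ solutions.

Otherwise $k\le|L\cap A|<2k$ for one of $O(\log p)$ values $k=2^ik_0$. For each such $k$, Lemma~\ref{lem-st} shows that there are $O(w+w^2/k^2)$ pairs $(z,L)$. Each pair extends to at most $4k^2$ solutions, by choosing $x$ and $y$. It also extends to at most $w$ solutions, because $z'$ determines $x$ and $y$ by orthogonal projection. So each $k$ contributes $O(w^2)$ solutions.
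\end{proof}

\subsection{Norms of submatrices}

\begin{lem}\label{lem-sub}
Let $a,b\ge p$. Every submatrix of $S$ with at most $a$ rows and at most $b$ columns has spectral norm $O\big(p^{1/8}(ab)^{3/8}\log^{5/4}p\big)$.
\end{lem}
\begin{proof}
On $\F_{p^2}\times\F_p$ define the non-degenerate pairing $(x,s)\cdot(y,t)=\Tr(xy)+st$. The entries of $F_\psi$ are $\psi(\phi(x)\cdot\phi(y))$. Fix $\psi\ne1$. Let $f$ and $g$ be functions bounded by $1$ and supported on sets $A$ and $B$. We claim that
\begin{equation}\label{eq-cs}
|f^tF_\psi g|\le\sqrt{|A||B|}\,\big(p^3E(A)E(B)\big)^{1/8}.
\end{equation}
Let $r_A(u)$ be the number of ways to write $u=\phi(x)-\phi(x')$ with $x,x'\in A$, and define $r_B$ in the same way. Then $\|r_A\|_2^2=E(A)$, $\|r_B\|_2^2=E(B)$ and $\|r_B\|_1=|B|^2$. Cauchy--Schwarz in $x$ gives
$$|f^tF_\psi g|^2\le|A|\sum_vr_B(v)\Big|\sum_{x\in A}\psi(\phi(x)\cdot v)\Big| .$$
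Cauchy--Schwarz in $v$, with weights $r_B(v)$, then gives
$$|f^tF_\psi g|^4\le|A|^2|B|^2\sum_{u,v}r_A(u)r_B(v)\psi(u\cdot v)\le|A|^2|B|^2\,p^{3/2}\|r_A\|_2\|r_B\|_2 .$$
The last step uses that the matrix $(\psi(u\cdot v))$ has norm $p^{3/2}$. This proves (\ref{eq-cs}).

Now let $f$ be a unit vector with at most $a$ non-zero entries. Sorting them by size, we can write $f=\sum_{2^i\le a}2^{-i/2}f_i$, where $f_i$ is bounded by $1$ and has at most $2^i$ non-zero entries. Do the same for a unit vector $g$ with at most $b$ non-zero entries. Since $a\ge p$,
$$\sum_{2^i\le a}\big(4^i+8^i/p\big)^{1/8}\ll(a^3/p)^{1/8},$$
and likewise for $b$. So (\ref{eq-cs}) and Lemma~\ref{lem-energy} give
$$|f^tF_\psi g|\ll\Big(p^3\cdot\frac{a^3}p\cdot\frac{b^3}p\cdot\log^2p\Big)^{1/8}=p^{1/8}(ab)^{3/8}\log^{1/4}p .$$
The corresponding submatrix of $\frac1p\mathbf 1$ has norm at most $\min(\sqrt{ab},p^2)/p\le(ab)^{3/8}$. The lemma follows from (\ref{eq-fourier}).
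\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-square}]
By Lemma~\ref{lem-global}, we may take $\lambda=Cp\log p$ for a constant $C\geq1$. Let $h=N/\sr(S)$, and put
$$a=128\lambda^4/h^3,\qquad b=20\lambda^2/h .$$
Theorem~\ref{thm-forster} gives $h\le\lambda$, so $a,b\ge p$. Combining Theorem~\ref{thm-local} with Lemma~\ref{lem-sub},
$$h\ll p^{1/8}\big(\lambda^6/h^4\big)^{3/8}\log^{5/4}p .$$
Hence $h^{5/2}\ll p^{19/8}\log^{7/2}p$, that is, $h\ll p^{19/20}\log^{7/5}p$. As $N=p^2-1$, we conclude that $\sr(S)=\Omega(N^{21/40}/\log^{7/5}N)$.
\end{proof}

\section{Proof of the bound for constant VC dimension}\label{sec:vc}

We now prove Theorem~\ref{thm-vc}. Fix an integer $k\ge\max(3,3/\eps)$, and let $q$ be a prime. The rows of $S$ are the $n=q^k$ points $x\in\F_q^k$. The columns are the polynomials $f$ in $k$ variables over $\F_q$ of degree less than $2k$. These form a space of dimension $d=\binom{3k-1}k$, so there are $q^d\le n^d$ columns. Let $S_{x,f}=1$ if $f(x)=0$, and let $S_{x,f}=-1$ otherwise.

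The evaluations at any $d+1$ points satisfy a non-trivial linear relation. If $x$ has a non-zero coefficient in this relation, then no $f$ vanishes at all of these points except $x$. So the VC dimension is at most $d$.

Let $Z_{x,f}=q-1$ if $f(x)=0$, and let $Z_{x,f}=-1$ otherwise. Then $S_{x,f}Z_{x,f}\ge1$. By interpolation, the values of a random $f$ at any $2k$ points are independent and uniform. So the $2k$-th moment of $\ip{a}{Z_f}$ equals that of $\sum_xa_x\zeta_x$, where the $\zeta_x$ are independent, have mean zero, and take values in $\{-1,q-1\}$.

Let $\zeta_x'$ be independent copies of the $\zeta_x$. The variables $\zeta_x-\zeta'_x$ are symmetric and bounded by $q$. By Jensen's inequality and the moment bound for independent signs,
$$\E\Big(\sum_xa_x\zeta_x\Big)^{2k}\le\E\Big(\sum_xa_x(\zeta_x-\zeta'_x)\Big)^{2k}\le q^{2k}k^k\|a\|_2^{2k}.$$
Thus $Z$ is $(k,kq^2)$-bounded, and Theorem~\ref{thm-moment} gives
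$$\sr(S)\ge\big(n^{1-2/k}/k\big)^{k/(k+1)}\ge n^{1-3/k}/k=\Omega(n^{1-\eps}).\eqno\qed$$

\end{document}
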